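\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
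\newcommand{\LL}{\mathbb L}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Bun}{\mathfrak{Bun}}
\newcommand{\Nil}{\mathfrak{Nil}}
\newcommand{\Ch}{\mathfrak{Ch}}
\newcommand{\Fl}{\mathfrak{Fl}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\epsilon}

\title[Motivic mirror symmetry via the nilpotent cone]
{Motivic mirror symmetry for Higgs bundles\\ via the nilpotent cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hoskins and Pepin Lehalleur showed that, for coprime rank and degree and over
any algebraically closed field in which the rank is invertible, the motive of
the $\SL_n$-Higgs moduli space is isomorphic to the twisted orbifold motive of
the $\PGL_n$-Higgs moduli space. We give a direct proof which is the same in
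every characteristic and assumes no earlier form of mirror symmetry. We stratify
the nilpotent cone by Jordan type. This shows that the motives are abelian, and
it expresses their classes through the poles at roots of unity of a sum over
partitions. The two sides then agree because the zeta function of a cyclic cover
is a product of $L$-functions. No perverse sheaves, support theorems, vanishing
or nearby cycles, or $p$-adic or motivic integration are used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field and $C$ a smooth projective connected
curve over $k$ of genus $g\geq2$, with Jacobian $J$. Fix a rank $n$ invertible
in $k$, a degree $d$ prime to $n$, and $L\in\Pic^d(C)$. Stable Higgs bundles
$(E,\theta\colon E\to E\otimes\omega_C)$ of rank $n$ and degree $d$ are
parametrised by a smooth quasi-projective variety $\cM=\cM_{n,d}(C)$, which
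carries a universal family. The Hitchin map, which records the characteristic
polynomial of $\theta$, is proper \cite{Hit,Nit}. Its fibre over zero is the
\emph{nilpotent cone} $\cN=\cN_{n,d}(C)$.

\subsection{Mirror symmetry for $\SL_n$ and $\PGL_n$}

The $\SL_n$-Higgs moduli space $\cM_L\subset\cM$ is defined by $\det E\simeq L$
and $\mathrm{tr}\,\theta=0$. The group $\Gamma=J[n]$ acts on it by tensor
product, and the $\PGL_n$-Higgs moduli space is the orbifold
$\overline{\cM}=[\cM_L/\Gamma]$, which has a natural gerbe $\delta_L$. Put
$\Lambda=\QQ(\zeta_n)\subset\CC$ and identify $\mu_n(k)$ with $\mu_n(\Lambda)$.
For $\gamma\in\Gamma$, let $\kappa(\gamma)$ be the character of $\Gamma$ given
by the Weil pairing with $\gamma$, and let $\cM_\gamma\subset\cM_L$ be the fixed
locus of $\gamma$. The twisted orbifold motive is defined in \cite[\S5]{HPL} as
\[
M_{\mathrm{orb}}(\overline{\cM},\delta_L)
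=\bigoplus_{\gamma\in\Gamma}M(\cM_\gamma)_{\kappa(\gamma)}\{d_\gamma\},
\qquad d_\gamma=n\Big(n-\frac{n}{\ord\gamma}\Big)(g-1).
\]
Here a subscript denotes an isotypical component and $\{j\}=(j)[2j]$.

Hausel and Thaddeus \cite{HT} conjectured that $\cM_L$ and
$(\overline{\cM},\delta_L)$ have the same Hodge numbers. This was proved by
Groechenig, Wyss and Ziegler \cite{GWZ} with $p$-adic integration. Loeser and
Wyss \cite{LW} refined it to virtual motives with motivic integration. Maulik
and Shen \cite{MS} refined it to Hodge structures with the decomposition
theorem, support theorems, the correspondences of Ng\^o and Yun, and vanishing
cycles.

\subsection{Results and methods}

We give a new proof of the main theorem of Hoskins and Pepin Lehalleur
\cite[Theorem 1.1]{HPL}, including its refinement by characters.

\begin{thm}[Motivic mirror symmetry]\label{main}
For each $\gamma\in\Gamma$, with $\kappa=\kappa(\gamma)$, there is an
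isomorphism $M(\cM_L)_\kappa\simeq M(\cM_\gamma)_\kappa\{d_\gamma\}$ in
$\DM(k,\Lambda)$. Consequently
\[
M(\cM_L)\simeq M_{\mathrm{orb}}(\overline{\cM},\delta_L).
\]
\end{thm}

The proof in \cite{HPL} starts from the theorem of Maulik and Shen and lifts
their map using motivic vanishing cycles on Artin stacks. It shows that the
motives are abelian by wall-crossing for chains, applies conservativity of the
Betti realisation, and reaches positive characteristic by motivic nearby cycles.

Our proof has one geometric source, the stratification of the nilpotent cone by
Jordan type. In \S\ref{sec ab} we combine it with the localisation sequence for
Chow groups to show that both sides are abelian Chow motives. It then suffices
to compare their classes modulo numerical equivalence. These are read off from
the logarithm of a series $\sum_\lambda T^{|\lambda|}\Omega_\lambda(z)$ indexed
by partitions. For the left side we form this series on $C$, and for the right
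side on the cyclic cover $C'$ defined by $\gamma$.

In \S\ref{sec series} we write $\Omega_\lambda$ as a product of $L$-functions,
one for each box of $\lambda$, times a factor without poles which we never need
to compute. In \S\ref{sec mirror} we show that the logarithm has only simple
poles, and that its residues see only the product of the $L$-functions along a
horizontal strip of boxes. Along such a strip on $C$ the characters run through
all powers of $\kappa$, so this product is built from the zeta function of $C'$.
Theorem \ref{main} follows.

The same computation gives a statement which is expected in \cite[\S1.2]{HPL}.

\begin{cor}[Motivic $\chi$-independence for $\SL_n$]\label{chi}
The isomorphism class of $M(\cM_L)$ in $\DM(k,\Lambda)$ is the same for all $L$
of degree prime to $n$.
\end{cor}

Unlike \cite{HPL}, we do not construct a preferred isomorphism, or a morphism
over the Hitchin base. We consider only Higgs fields with values in $\omega_C$.

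\subsection{Related works}

Our count follows the plan of Schiffmann \cite{Sch} and Mozgovoy--Schiffmann
\cite{MoS} for $\GL_n$. The use of truncation, the fibration of Proposition
\ref{jordan} and the product over boxes come from those papers; see also
\cite{Boz}. Fedorov, Soibelman and Soibelman \cite{FSS} made this count motivic.
We borrow their use of generic points, and Lemma \ref{forget} is a uniform,
twisted form of their version of Harder's residue theorem.

Mellit \cite{Mel} found that Schiffmann's terms split into an explicit product
and a factor which does not affect the residue, and proved this with Macdonald
polynomials. We use his idea, but replace its proof by the short Lemma
\ref{wkb}. That lemma is a form of the usual semiclassical analysis of
$q$-hypergeometric sums; compare \cite[\S6]{KS} and, for the splitting into
congruence classes at roots of unity, \cite{GZ}. None of the counting formulae
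in these papers is assumed here.

Chaudouard \cite{Cha} counts $\SL_n$-Hitchin bundles over finite fields using
characters of the determinant and cyclic covers. His comparison with the covers
rests on a fundamental lemma and a support theorem.

In \S\ref{sec ab} we use a variant of the Chow--K\"unneth generation property
\cite{Tot,CL}, framings in the style of \cite{BGL}, and the observation from
\cite[\S4]{HPL} that fixing the determinant can be handled on products of
\'etale covers of $C$. Identities of classes are lifted to isomorphisms as in
\cite[\S2]{FHPL}.

\subsection*{Motivic set-up}

Motives are covariant and have coefficients in $\Lambda$. Chow motives form a
full subcategory of $\DM(k,\Lambda)$. A Chow motive is \emph{abelian} if it is a
summand of a finite sum of twists $M(Y)\{j\}$, with $Y$ a product of smooth
projective curves. We use the following general facts.
\begin{enumerate}[(M1)]
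\item Motives of smooth varieties have Gysin triangles. Motives with compact
support $M^c$ have localisation triangles and agree with $M$ on proper
varieties. Both satisfy the K\"unneth formula and homotopy invariance. For $W$
smooth, projective and connected,
$\Hom(M(W)\{j\},M^c(Y))=\CH_{j+\dim W}(W\times Y)_\Lambda$. For Chow motives
$A,B$ we have $\Hom(A,B[1])=0$. See \cite{Voe,Kel}.
\item The thick subcategory generated by a collection of Chow motives has the
same Grothendieck group as the additive category of summands of their finite
sums \cite{Bon1,Bon2}. By alterations \cite{dJ} and induction on the dimension,
$M^c(Y)$ lies in the thick subcategory generated by smooth projective varieties
of dimension at most $\dim Y$.
\item Numerical motives form a semisimple abelian category \cite{Jan}, and a
numerically trivial endomorphism of an abelian Chow motive is nilpotent
\cite{Kim}. Hence two abelian Chow motives with the same class in the
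Grothendieck group of numerical motives are isomorphic.
\end{enumerate}

\noindent\textbf{Notation.} A variety is a separated $k$-scheme of finite type.
Stacks have affine stabilisers. A morphism of stacks is an \emph{affine
fibration of dimension $t$} if its fibre over each field-valued point has the
form $\mathbb A^a\times B\GG_a^b$ with $a-b=t$. On a curve $X$ of genus $g_X$ we
write $\mu$ for the slope, and
\[
\chi(F,V)=(1-g_X)\rk F\rk V+\rk F\deg V-\rk V\deg F
\]
for the Euler form. A box $s$ of a partition has $a(s)$ boxes to its right and
$l(s)$ boxes below it. The $i$th basis vector of $\ZZ^n$ is $1_i$.

\section{Background on Higgs moduli spaces and nilpotent cones}

From now on we fix $\gamma\in\Gamma$ and put $\kappa=\kappa(\gamma)$,
$m=\ord\gamma$ and $n'=n/m$. In this section we rewrite both sides of Theorem
\ref{main} in terms of nilpotent cones, and we describe the Jordan strata.

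\subsection{Determinant covers and cyclic covers}\label{sec covers}

Fix $x_0\in C$, and define a homomorphism $\beta\colon\Pic(C)\to J$ by
$\beta(P)=P^{-1}(\deg P\cdot x_0)$. Given a morphism $P\colon\cY\to\Pic(C)$, let
$\wt\cY\to\cY$ be the $\Gamma$-torsor obtained by pulling back
$[n]\colon J\to J$ along $\beta\circ P$. On spaces of Higgs bundles we always
take $P=\det E$.

The map $x\mapsto\cO(-x)$ gives a connected cover $\wt C\to C$. Put
$C'=\wt C/\ker\kappa$ and $G=\Gamma/\ker\kappa$, so that $\kappa$ identifies $G$
with $\mu_m$. By the definition of the Weil pairing, $\pi\colon C'\to C$ is the
cyclic cover with $\pi_*\cO_{C'}=\bigoplus_{a=0}^{m-1}\gamma^a$. Its genus $g'$
satisfies $g'-1=m(g-1)$. The group $G$ acts by pushforward on
$\cM'=\cM_{n',d}(C')$ and on its nilpotent cone $\cN'$.

\begin{lemma}\label{covers}
We have $M(\wt\cM)_\kappa\simeq M(\cM_L)_\kappa\otimes M(J)$ and
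$M(\cM')_{\kappa^{-d}}\simeq M(\cM_\gamma)_\kappa\otimes M(J)$.
\end{lemma}

\begin{proof}
Choose $P_0\in J$ with $P_0^n=\beta(L)$. The map
\[
\cM_L\times J\times H^0(\omega_C)\to\wt\cM,\qquad
((E,\theta),P,\eta)\mapsto((E\otimes P^{-1},\theta+\eta),P\otimes P_0)
\]
is an isomorphism, and is equivariant for the diagonal action of $\Gamma$ on
$\cM_L\times J$. The group $\Gamma$ acts trivially on $M(J)$, because $[n]$ is
$\Gamma$-invariant and induces an automorphism of $M(J)$. This proves the first
claim. By restriction we also get
$M(\wt{\cM^\gamma})_\kappa\simeq M(\cM_\gamma)_\kappa\otimes M(J)$, where
$\cM^\gamma$ is the fixed locus of $\gamma$ in $\cM$.

Next, $\pi_*\colon\cM'\to\cM^\gamma$ is a $G$-torsor, as in \cite{NR} and
\cite[\S7]{HT}. Indeed, writing a stable Higgs bundle $E$ as $\pi_*E'$ amounts
to choosing an isomorphism $E\otimes\gamma\simeq E$ whose $m$th power is the
identity, and these choices form a $\mu_m$-torsor over $\cM^\gamma$. If
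$\pi_*E'$ is stable then so is $E'$. Conversely, if $E'$ is stable then
$\pi^*\pi_*E'=\bigoplus_\sigma\sigma_*E'$ is semistable, so $\pi_*E'$ is
semistable and hence stable.

The tautological map $C'\to J/\ker\kappa$ is $G$-equivariant. It extends
additively to a homomorphism $\beta'\colon\Pic(C')\to J/\ker\kappa$ which lifts
$\beta\circ\Nm$ and satisfies $\beta'(\sigma_*P)=\beta'(P)-\deg P\cdot\sigma$.
The line bundles $\det\pi_*E'$ and $\Nm\det E'$ differ by a constant. So a
translate of $\beta'\circ\det$ defines a map
$\cM'\to\wt{\cM^\gamma}/\ker\kappa$ over $\cM^\gamma$, which turns the action of
$\sigma$ into that of $\sigma^{-d}$. Both sides are $G$-torsors and $d$ is prime
to $m$, so this map is an isomorphism. The second claim follows.
\end{proof}

\subsection{The scaling action}

\begin{lemma}\label{bb}
For every character $\psi$ of $\Gamma$, respectively of $G$, we have
$M(\wt\cM)_\psi\simeq M(\wt\cN)_\psi$, respectively
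$M(\cM')_\psi\simeq M(\cN')_\psi$. These are Chow motives.
\end{lemma}

\begin{proof}
Let $\GG_m$ scale the Higgs field. As the Hitchin map is proper, the fixed
components $F$ are smooth and projective, every point has a limit at $0$, and
exactly the nilpotent points have a limit at $\infty$. Apply the
Bia{\l}ynicki-Birula decomposition (\cite{BB}, see also
\cite[Appendix A]{HPL0}). The moduli space is the union of the attracting affine
bundles $F^+\to F$, and the nilpotent cone is the union of the repelling affine
bundles $F^-\to F$. The codimension $c_F$ of $F^+$ equals the rank of $F^-$.
Both decompositions are filtered by the $\GG_m$-weights of an ample line bundle,
which we choose invariant under the finite group. By (M1), the isotypical parts
of the resulting Gysin and localisation triangles split. Both motives are
therefore isomorphic to $(\bigoplus_FM(F)\{c_F\})_\psi$.
\end{proof}

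\subsection{Jordan types and chains}\label{sec jordan}

Here $X$ is a smooth projective geometrically connected curve over any field,
and $\omega=\omega_X$. For a nilpotent Higgs bundle $(E,\theta)$ on $X$, put
\[
K_j=\ker\theta^j,\qquad V_j=(K_j/K_{j-1})\otimes\omega^{1-j}.
\]
The $V_j$ are vector bundles, and $\theta$ induces injections of sheaves
$V_1\supset V_2\supset\cdots$. The \emph{type} of $E$ is the list
$\alpha=(r_j,d_j)_j$ of their ranks and degrees. The $r_j$ are the column
heights of a partition $\lambda$ of $\rk E$, and
\begin{equation}\label{det}
\det E\simeq\omega^{\sum_{s\in\lambda}a(s)}\otimes\bigotimes_j\det V_j.
\end{equation}
Let $\Nil_\alpha$ be the stack of nilpotent Higgs bundles of type $\alpha$.
These stacks are the flattening strata for the cokernels of the powers of
$\theta$. Let $\Ch_\alpha$ be the stack of chains of injections $V_\bullet$ of
type $\alpha$, and put
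\[
\Delta(\alpha)=\sum_j\big(\chi(V_{j+1},V_j)-\chi(V_j,V_j)\big).
\]

\begin{lemma}\label{ext}
Let $\varphi\colon F'\to F$ be a map of vector bundles on $X$ with kernel $U$
and cokernel $T$, and let $\iota\colon U\to V$ be a map to a vector bundle.
Consider extensions $0\to V\to E\to F\to0$ together with a lift $F'\to E$ of
$\varphi$ restricting to $\iota$ on $U$. They form a trivial torsor under the
stack $[\Ext^1(T,V)/\Hom(T,V)]$. In a family where $T$ is finite and flat over
the base, they form a torsor under a vector bundle.
\end{lemma}

\begin{proof}
Let $I$ be the image of $\varphi$. Pushing out $F'$ along $\iota$ gives an
extension $E_0$ of $I$ by $V$, and a lift is an isomorphism of extensions
$E_0\simeq E\times_FI$. Now use the triangle
$R\Hom(T,V)\to R\Hom(F,V)\to R\Hom(I,V)$ and the vanishing of $\Ext^2(T,V)$. In
a family as stated, the same argument applies over affine opens of the base,
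where $R\Hom(T,V)[1]$ is a vector bundle.
\end{proof}

\begin{prop}\label{jordan}
The map $\Nil_\alpha\to\Ch_\alpha$ is a composite of affine fibrations of total
dimension $(g_X-1)|\lambda|^2-\Delta(\alpha)$.
\end{prop}

\begin{proof}
We induct on the length of the chain. Suppose that the chain and the quotient
$(\bar E,\bar\theta)$ of $E$ by $K_1=V_1$ are given. The map
$\bar\theta\colon\bar E\otimes\omega^{-1}\to\bar E$ has kernel $V_2$. To give
$(E,\theta)$ is to give an extension of $\bar E$ by $V_1$ and a lift of
$\bar\theta$ which restricts to the inclusion $V_2\subset V_1$; such a lift is
injective, so that $\ker\theta=V_1$. By Lemma \ref{ext} this step is an affine
fibration of dimension
\[
-\chi(\operatorname{coker}\bar\theta,V_1)
=(2g_X-2)\,r_1(|\lambda|-r_1)-\chi(V_2,V_1).
\]
Since $-\chi(V_1,V_1)=(g_X-1)r_1^2$, the formula follows.
\end{proof}

\section{Motives of nilpotent cones}\label{sec ab}

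In this section we prove that the motives in Theorem \ref{main} are abelian. We
work with a weaker property which passes to open subsets. This lets us ignore
stability.

\begin{defn}
A variety $Y$ is \emph{tame} if every morphism from a Chow motive to $M^c(Y)$
factors through an abelian Chow motive.
\end{defn}

\begin{lemma}\label{tame}\leavevmode
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $Y$ is tame, then so are its open subsets, its images under proper
surjections, and torsors under vector bundles over it.
\item Let $Z\subset Y$ be closed with tame complement. Then every morphism from
a Chow motive to $M^c(Y)$ is the sum of one which factors through an abelian
Chow motive and one which factors through $M^c(Z)$. In particular, $Y$ is tame
if $Z$ is also tame.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case of (i), with $Y'$ the new variety, there is a map
$M^c(Y)\{j\}\to M^c(Y')$. It induces a surjection
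$\CH_*(W\times Y)_\Lambda\to\CH_*(W\times Y')_\Lambda$ for all $W$. By (M1),
every morphism from a Chow motive to $M^c(Y')$ therefore lifts to $M^c(Y)\{j\}$.

For (ii), take $f\colon A\to M^c(Y)$. Its restriction to $M^c(Y\setminus Z)$
factors through an abelian Chow motive $B$. Lift $B\to M^c(Y\setminus Z)$ to
$M^c(Y)$. The difference between $f$ and $A\to B\to M^c(Y)$ factors through
$M^c(Z)$, by the localisation triangle.
\end{proof}

\begin{thm}\label{abelian}
The motives $M(\wt\cN)$, $M(\cM_L)$ and $M(\cM_\gamma)_\kappa$ are abelian Chow
motives.
\end{thm}

\begin{proof}
It is enough to show that $\wt\cN$ is tame. Indeed, the identity of the Chow
motive $M(\wt\cN)$ then factors through an abelian one. By Lemmas \ref{covers}
and \ref{bb}, $M(\cM_L)$ and $M(\cM)$ are summands of $M(\wt\cN)$. The result
for $(C',n')$ then shows that $M(\cM')$ is abelian, and $M(\cM_\gamma)_\kappa$
is a summand of it.

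Hilbert polynomials of cokernels are semicontinuous, so the finitely many Jordan
strata of $\cN$ can be ordered to give a filtration by closed subsets. By Lemma
\ref{tame}(ii), it suffices to treat $\wt S$ for the stratum $S\subset\cN$ of a
fixed type $\alpha$.

\emph{Step 1: framed Higgs bundles.} Take a divisor $D$ on $C$ and put
$O_j=\cO(-D)^{\oplus(r_j-r_{j+1})}$. A \emph{framing} of a nilpotent Higgs
bundle of type $\alpha$ is a tuple of maps
$s_j\colon O_j\otimes\omega^{j-1}\to K_j$ such that the induced maps
\begin{equation}\label{frame}
V_{j+1}\oplus O_j\to V_j
\end{equation}
are injective. Equivalently, the $s_j$ generate a Jordan basis at the generic
point of $C$. Let $Y$ parametrise framed Higgs bundles, stable or not, and let
$Q$ parametrise systems of injections \eqref{frame}. The two sides of
\eqref{frame} have equal rank. After dualising, $Q$ is therefore a tower of Quot
schemes of torsion quotients, and so it is projective.

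By factoring each map \eqref{frame} into modifications of length one, we obtain
a surjection $Q^+\to Q$, where $Q^+$ is an iterated projective bundle over a
power $C^l$. Over $(x_1,\dots,x_l)$, the line bundle \eqref{det} is a fixed line
bundle twisted by a fixed integral combination of the $x_i$. Hence the torsor
$\wt Q$ becomes trivial on $Q^+\times_{C^l}\wt C^l$. This variety is smooth and
projective with abelian motive, so $\wt Q$ is tame by Lemma \ref{tame}(i).

We recover $Y$ from $Q$ as in Proposition \ref{jordan}, now lifting the framing
together with $\bar\theta$. That is, we apply Lemma \ref{ext} to
\[
(\bar\theta,\bar s_2,\bar s_3,\dots)\colon
(\bar E\otimes\omega^{-1})\oplus\bigoplus_{j\geq2}(O_j\otimes\omega^{j-1})
\to\bar E.
\]
The kernel is still $V_2$, and the cokernel is now finite and flat over the
base. Thus $Y\to Q$ is a tower of torsors under vector bundles. So $\wt Y$ is
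tame, and so is its open subset $\wt Y^{\mathrm{st}}$ of stable objects.

\emph{Step 2: forgetting the framing.} Fix an integer $t>0$. Take $D$ so large
that, for every point of $S$ and all $x_1,\dots,x_t\in C$, each bundle
$K_j\otimes\omega^{1-j}(D-\sum x_i)$ has vanishing $H^1$. The nonzero tuples
$(s_j)$ up to a scalar then form a projective bundle $\PP\to S$, say of relative
dimension $a$, and $Y^{\mathrm{st}}$ is open in $\PP$. Its complement $Z$ has
codimension at least $t$ in each fibre. To see this, choose $t$ distinct points
at which all maps $V_{j+1}\to V_j$ are injective on fibres. The values of
$(s_j)$ at these points can be prescribed independently, and on $Z$ a
determinant vanishes at each of them.

Now take $f\colon M(W)\{i\}\to M^c(\wt S)$ with $W$ smooth, projective and
connected, and choose $t>\dim S-i$. Then $\dim Z<i+a$, so
$\Hom(M(W)\{i+a\},M^c(\wt Z))=0$ by (M1). The motive $M^c(\wt S)\{a\}$ is a
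summand of $M^c(\wt\PP)$. By Lemma \ref{tame}(ii) for $\wt Z\subset\wt\PP$, the
morphism $f\{a\}$ factors through an abelian Chow motive. So $\wt S$ is tame.
\end{proof}

\section{Twisted classes of stacks}\label{sec classes}

In this section we set up the ring in which we count, and a notation which
treats $C$ and $C'$ together.

\subsection{A completed Grothendieck ring}

Let $R_0$ be the Grothendieck ring of numerical motives, tensored with $\CC$.
The simple objects form a basis. Say that an element has \emph{weight $\leq w$}
if it is a linear combination of simple constituents of Chow motives whose
$\ell$-adic homology vanishes in degrees $>w$; here $\ell$ is invertible in $k$
and we fix $\Lambda\subset\overline{\QQ}_\ell$. This filtration is exhaustive
and multiplicative. It is also separated. Indeed, if a simple object occurs in
two Chow motives, then some morphism between them is not numerically trivial,
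and so their homologies are nonzero in a common degree.

Let $R\supset R_0$ be the completion as $w\to-\infty$, and let
$\LL=[\Lambda\{1\}]$. The elements $\LL^i-1$ for $i>0$, and the class $[M(J)]$,
are invertible in $R$: each is a power of $\LL$ plus terms of lower weight. We
write $R\langle u_1,\dots,u_n\rangle$ for the ring of power series whose
coefficients tend to zero. The filtration is $\CC$-linear, so such a series has
a value and a Taylor expansion at every point of $\CC^n$.

\subsection{Classes of stacks}\label{sec stacks}

By (M2), each summand of $M^c(Y)$ has a class in $R_0$ of weight
$\leq2\dim Y$. Let $\cY$ be a stack of finite type with a $\Gamma$-action. By
\cite[Proposition 3.5.9]{Kre} applied to $[\cY/\Gamma]$, it is stratified by
stacks $[Y_i/H_i]$, where $H_i$ is a product of general linear groups and $Y_i$
is a variety with an action of $\Gamma\times H_i$. For a character $\psi$ of
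$\Gamma$, put
\[
[\cY]_\psi=\sum_i[M^c(Y_i)_\psi]/[M^c(H_i)]\in R.
\]
An equivariant $H_i$-torsor multiplies classes by $[M^c(H_i)]$, since a frame
bundle is an iterated complement of subbundles in vector bundles. Comparing two
presentations through their fibre product shows that $[\cY]_\psi$ is well
defined.

\begin{defn}\label{settings}
In each of the following settings we define a curve $X$, a rank $n_X$, a period
$m_X$, and a class $\langle\cY,P\rangle\in R$ for stacks $\cY$ of finite type
with a map $P\colon\cY\to\Pic(X)$.
\begin{itemize}
\item[(A)] Take $X=C$, $n_X=n$, $m_X=m$ and
$\langle\cY,P\rangle=[\wt\cY]_\kappa$.
\item[(B)] Fix $\sigma\in G$, and take $X=C'$, $n_X=n'$ and $m_X=1$. Here $\cY$
is required to carry a $G$-action, $P$ plays no role, and
$\langle\cY,P\rangle=\sum_{\psi\in\widehat G}\psi(\sigma)[\cY]_\psi$.
\end{itemize}
\end{defn}

In both settings, $\langle\cY,P\rangle$ is additive over stratifications and has
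weight $\leq2\dim\cY$. The K\"unneth formula gives
$\langle\cY\times\cY',P\otimes P'\rangle
=\langle\cY,P\rangle\langle\cY',P'\rangle$. The class does not change if $P$ is
multiplied by a constant or by the $m_X$th power of another map to $\Pic(X)$,
because in (A) it only depends on the $G$-torsor $\wt\cY/\ker\kappa$.

By the definition and noetherian induction, we may compute the class of a stack
over a base $\cS$ after pulling back to small dense opens of integral varieties
mapping to $\cS$ in (A), or to $[\cS/G]$ in (B). In doing so we may use any
choice which is available over an arbitrary field. In particular, if $P$ comes
from the base, an affine fibration of dimension $t$ multiplies classes by
$\LL^t$. In (B) the condition on fibres must hold for the quotients by $G$. This
will need no separate check: a field-valued point of such a quotient is an
object on a twisted form of $C'$, and our descriptions of fibres hold for curves
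over any field.

\subsection{Zeta functions}

For $a\in\ZZ$, put $\delta_a=1$ if $m_X\mid a$ and $\delta_a=0$ otherwise. With
$D$ the universal divisor over the symmetric power $X^{(l)}$, define
\[
Z_a(x)=\sum_{l\geq0}\langle X^{(l)},\cO(-aD)\rangle x^l,\qquad
p_a(x)=1-\delta_ax,\qquad Z_a^*(x)=p_a(x)Z_a(x\LL^{-1}).
\]
These only depend on $a$ modulo $m_X$. When we compare the two settings, we
write $Z_a^C$ for $Z_a$ in (A) and $Z^\sigma$ for $Z_a$ in (B).

\begin{lemma}\label{zeta}\leavevmode
\begin{enumerate}[label=\emph{(\roman*)}]
\item We have $Z^\sigma(x)=\prod_{a=0}^{m-1}Z^C_a(\kappa(\sigma)^ax)$.
\item The series $Z_a^*(x)$, and $Z_a(x\LL^{-q})$ for $q\geq2$, are units in
$R\langle x\rangle$.
\item Put $v_1=Z_0^*(1)$. For the stack $\Bun_{1,e}$ of line bundles $P$ of any
degree $e$ on $X$, we have
$\LL^{1-g_X}\langle\Bun_{1,e},P^a\rangle=\delta_av_1$.
\end{enumerate}
\end{lemma}

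\begin{proof}
Put $M_a=M(C')_{\kappa^a}$. For $l\geq1$, the $G$-torsor on $C^{(l)}$ defined by
$\cO(-D)$ is the quotient of $(C')^l$ by $\ker(G^l\to G)\rtimes S_l$. Taking its
$\kappa^a$-part gives $Z_a^C(x)=\sum_l[\Sym^lM_a]x^l$. Now (i) follows by taking
symmetric powers of $M(C')=\bigoplus_aM_a$.

If $m\nmid a$, then $M_a$ has homology only in degree $1$. The motive $M_0=M(C)$
is the sum of $\Lambda\{1\}$ and a motive with homology in degrees $0$ and $1$.
So each series in (ii) has constant term $1$, and its coefficient of $x^l$ has
weight $\leq-l$. The same then holds for its inverse, which proves (ii).

For $l>2g_X-2$, the variety $X^{(l)}$ is the complement of the zero section in
the vector bundle over $\Bun_{1,-l}$ with fibres $\Hom(P,\cO)$. Thus
\[
\LL^{-l}\langle X^{(l)},\cO(-aD)\rangle
=(\LL^{1-g_X}-\LL^{-l})\langle\Bun_{1,-l},P^a\rangle.
\]
By (ii), the left side tends to $\delta_av_1$ as $l\to\infty$. The last factor
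is periodic in $l$, as we can tensor with $\omega$. This proves (iii).
\end{proof}

For $q\geq1$ we put $v_q=v_1Z_0(\LL^{-2})\cdots Z_0(\LL^{-q})$, which is a unit
in $R$.

\section{A generating series for nilpotent Higgs bundles}\label{sec series}

Throughout this section we work in either setting of Definition \ref{settings}.
Our goal is the product formula of Proposition \ref{product}.

\subsection{Truncation and Harder--Narasimhan filtrations}

Call a vector bundle \emph{negative} if all its subsheaves have degree $\leq0$.
Negative bundles are closed under subsheaves and extensions, and those of given
rank and degree form an open substack of finite type. Call a nilpotent Higgs
bundle \emph{admissible} if $V_1=\ker\theta$ is negative. Then all $d_j\leq0$,
so by \eqref{det} only finitely many types occur in each rank and degree. Hence
admissible Higgs bundles of rank $r$ and degree $-e$ form a stack $\Nil^-_{r,e}$
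of finite type, which is empty for $e\ll0$. Define
\[
\Omega=\sum_{r,e}\LL^{(1-g_X)r^2}\langle\Nil^-_{r,e},\det\rangle\,T^rz^e
\in R((z))[[T]].
\]

\begin{prop}\label{hn}
If $e\geq0$ and $e\equiv-d$ modulo $n(2g-2)$, then the coefficient of
$T^{n_X}z^e$ in $\log\Omega$ is
\[
\Theta=\frac{\LL^{(1-g_X)n_X^2}}{\LL-1}\,
\langle\cN_{n_X,d}(X),\det\rangle.
\]
\end{prop}

\begin{proof}
Taking $\ker\theta$ is left exact, so admissible Higgs bundles are closed under
subobjects and extensions. Every subsheaf of $\ker\theta$ is a Higgs subsheaf,
so a semistable nilpotent Higgs bundle of slope $\leq0$ is admissible. Thus a
nilpotent Higgs bundle is admissible if and only if the part of positive slope
in its Harder--Narasimhan filtration is admissible.

For Higgs bundles $E',E''$ of ranks $r',r''$, the Euler form is
$-(2g_X-2)r'r''$, and $\Ext^2(E'',E')$ is dual to $\Hom(E',E'')$; see \cite{GK}
and \cite[\S2.2]{MoS}. Suppose that all Harder--Narasimhan slopes of $E'$ exceed
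those of $E''$. Then this $\Ext^2$ vanishes, so the extensions of $E''$ by $E'$
form an affine fibration of dimension $(2g_X-2)r'r''$. Such an extension is
nilpotent exactly when $E'$ and $E''$ are. The Harder--Narasimhan stratification
therefore gives
\[
\Omega=\Omega_+\prod_{\mu\leq0}\Omega_\mu.
\]
Here $\Omega_+$ is the part of $\Omega$ from objects with only positive slopes,
and $\Omega_\mu$ is the part from semistable objects of slope $\mu$. Both
include the zero object.

Only negative powers of $z$ occur in $\log\Omega_+$. Since $e$ is prime to
$n_X$, the monomial $T^{n_X}z^e$ is the first nonconstant one in
$\Omega_{-e/n_X}$. So the required coefficient is the normalised class of the
stack of stable nilpotent objects of rank $n_X$ and degree $-e$. As
$n_X(2g_X-2)=n(2g-2)$, tensoring with a power of $\omega$ changes the degree to
$d$. This stack is $\cN_{n_X,d}(X)\times B\GG_m$, because $\cM$ has a universal
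family. In (B) this holds equivariantly, since the gerbe is pulled back along
$\pi_*\colon\cM'\to\cM$.
\end{proof}

\subsection{Flags in negative bundles}

Let $I$ be a finite set of positive integers, and let $e,c\in\ZZ^I$. Write $i^-$
and $i^+$ for the neighbours of $i$ in $I\cup\{0\}$. Let $\Fl(I,e)$ be the stack
of flags of subbundles $(W_i)_{i\in I}$ with $\rk W_i=i$ and $\deg W_i=-e_i$,
and put $W_0=0$. This stack is an iterated vector bundle stack over the product
of the stacks of its graded pieces. So it is smooth, and its dimension is the
number $\Delta$ of \S\ref{sec jordan} for the flag viewed as a chain. Let
$\Fl^-(I,e)$ be the open substack where the largest bundle is negative. It is
empty unless $e\in\NN^I$. Put
\[
v_I=\prod_{i\in I}v_{i-i^-},\qquad
f_I(e)=v_I^{-1}\,\LL^{-\dim\Fl(I,e)}
\Big\langle\Fl^-(I,e),\bigotimes_{i\in I}(\det W_i)^{c_i}\Big\rangle,
\qquad f_\emptyset=1.
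\]
We suppress $c$ from the notation, and we restrict $e$ and $c$ when we pass to a
subset of $I$. The \emph{gap} at $i\in I$ is
$\mu(W_{i^+}/W_i)-\mu(W_i/W_{i^-})$, where the first slope is read as $0$ if
$i=\max I$.

\begin{lemma}\label{forget}
Along any sequence of vectors $e\in\ZZ^I$ for which the gap at $i$ tends to
$+\infty$, we have $f_I(e)-\delta_{c_i}f_{I\setminus i}(e)\to0$.
\end{lemma}

\begin{proof}
We induct on $i-i^-$. Suppose first that $i-i^-=1$, so that $P=W_i/W_{i^-}$ is a
line bundle. We have
$(\det W_i)^{c_i}=(\det W_{i^-})^{c_i}\otimes P^{c_i}$, and the first factor can
be ignored when $\delta_{c_i}=1$.

\emph{Case 1: $i-i^-=1$ and $i=\max I$.} Eventually $\deg P\leq0$, and then
$W_i$ is negative exactly when $W_{i^-}$ is. So $\Fl^-(I,e)$ is an affine
fibration over $\Fl^-(I\setminus i,e)\times\Bun_{1,\deg P}$, and Lemma
\ref{zeta}(iii) gives $f_I(e)=\delta_{c_i}f_{I\setminus i}(e)$.

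\emph{Case 2: $i-i^-=1$ and $i<\max I$.} Now $P$ is a line subbundle of
$A=W_{i^+}/W_{i^-}$, which has some rank $q\geq2$. We have
\begin{equation}\label{reldim}
\dim\Fl(I,e)-\dim\Fl(I\setminus i,e)=\chi(P,A)+g_X-1,\qquad
v_I/v_{I\setminus i}=v_1/Z_0(\LL^{-q}).
\end{equation}
Fix $t>0$, and call a bundle \emph{balanced} if its Harder--Narasimhan slopes
differ by at most $t$. A Harder--Narasimhan stratum with ranks $\rho_j$ and
decreasing slopes $\mu_j$ has codimension
$\sum_{j<j'}\rho_j\rho_{j'}(\mu_j-\mu_{j'}+g_X-1)$. So unbalanced bundles have
codimension $>t$. Hence $A$ is balanced outside codimension $>t$ in
$\Fl(I\setminus i,e)$, and $A/P$ is balanced outside codimension $>t$ in
$\Fl(I,e)$. Once the gap exceeds $t+2g_X-2$, we have $\Ext^1(P,A/P)=0$ wherever
$A/P$ is balanced, and so $\Fl(I,e)\to\Fl(I\setminus i,e)$ is smooth there. Thus
$A$ is also balanced outside codimension $>t$ in $\Fl(I,e)$. Since $t$ is
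arbitrary, it suffices to prove the lemma after restricting both stacks to the
open $\cS\subset\Fl^-(I\setminus i,e)$ where $A$ is balanced.

Let $s$ be the twisted class of $\cS$, divided by
$\LL^{\dim\Fl(I\setminus i,e)}$. For $l\geq0$, let $x_l$ be the twisted class of
the part of $\Fl(I,e-l1_i)$ over $\cS$, divided by $\LL^{\dim\Fl(I,e-l1_i)}$.
Define $y_l$ in the same way, with the same power of $\LL$, but allowing
$P\to A$ to be any nonzero map. Such a map is given by its saturation and an
effective divisor. By \eqref{reldim},
\[
y_l=\sum_{j\geq0}a_jx_{l+j},\qquad\text{where}\quad
\sum_ja_ju^j=Z_{c_i}(u\LL^{-q}).
\]
All $x_l$ have weight $\leq0$, and hence so do all $y_l$. Inverting gives
$x_0=\sum_la'_ly_l$, where $\sum_la'_lu^l=Z_{c_i}(u\LL^{-q})^{-1}$ and
$a'_l\to0$.

For fixed $l$, far enough along the sequence we have $\Ext^1(P,A)=0$ for all
balanced $A$ and all $P$ of the relevant degree, and $\chi(P,A)\to\infty$. The
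maps $P\to A$ then form a vector bundle over $\cS\times\Bun_{1,\deg P}$, and
Lemma \ref{zeta}(iii) gives $y_l=(1-\LL^{-\chi(P,A)})\,\delta_{c_i}v_1s$.
Therefore $x_0-\delta_{c_i}v_1s/Z_0(\LL^{-q})\to0$. By \eqref{reldim}, this is
the claim.

\emph{Case 3: $i-i^->1$.} Let $\tau$ be the gap at $i$. Add the index $h=i^-+1$
to $I$, with $c_h=0$ and with $e_h$ chosen so that
$\deg(W_h/W_{i^-})=\lfloor\mu(W_i/W_{i^-})-\tau/2\rfloor$. In $I'=I\cup\{h\}$,
the gaps at $h$ and at $i$ are at least $\tau/2-1$. So is the gap at $h$ in
$I'\setminus i$. By induction, the three differences
\[
f_{I'}-f_I,\qquad f_{I'}-\delta_{c_i}f_{I'\setminus i},\qquad
f_{I'\setminus i}-f_{I\setminus i}
\]
tend to zero, and the lemma follows.
\end{proof}

\begin{cor}\label{regular}
For $c\in\ZZ^n$, the series
\[
H_c(u)=\prod_{i=1}^np_{c_i}(u_i)\sum_{e\in\NN^n}f_{\{1,\dots,n\}}(e)\,u^e
\]
lies in $R\langle u_1,\dots,u_n\rangle$ and only depends on $c$ modulo $m_X$. If
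$I\subset\{1,\dots,n\}$ and $c_i=0$ for all $i\notin I$, then
\[
H_c(u)\big|_{u_i=1\text{ for }i\notin I}
=\prod_{i\in I}p_{c_i}(u_i)\sum_{e\in\NN^I}f_I(e)\,u^e.
\]
\end{cor}

\begin{proof}
For any $I$, consider a sequence of vectors $e\in\NN^I$ whose coordinates are
constant on a subset $I_0$ and tend to infinity elsewhere. We claim that
\begin{equation}\label{limit}
f_I(e)\to f_{I_0}(e)\prod_{i\in I\setminus I_0}\delta_{c_i}.
\end{equation}
It is enough to show that every such sequence has a subsequence with this limit.
By Lemma \ref{forget} and induction on $|I\setminus I_0|$, we only need to find
an index outside $I_0$ whose gap is unbounded above. Suppose that $I\neq I_0$
and there is no such index. Pass to a subsequence along which a fixed $e_i$ is
the largest coordinate. Then $i\notin I_0$, and the slope following $i$ is
$\geq0$. Let $i_0$ be the largest element of $I_0\cup\{0\}$ below $i$.
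Descending from $i$, the bound on the gaps shows that all slopes between $i_0$
and $i$ are bounded below. So $e_i-e_{i_0}$ is bounded above, which is a
contradiction.

Every unbounded sequence in $\NN^n$ has a subsequence of the above kind, with
some $e_i\to\infty$. Along it, the coefficient of $u^e$ in $H_c$ is a finite
signed sum of values of $f$, to each of which \eqref{limit} applies. If
$\delta_{c_i}=0$, all the limits vanish. If $\delta_{c_i}=1$, they cancel in
pairs because of the factor $1-u_i$. So the coefficients of $H_c$ tend to zero.
Finally, when we set $u_i=1$ for $i\notin I$, the sums over these $e_i$
telescope, and \eqref{limit} gives the last formula.
\end{proof}

\subsection{A product formula}

For $a\geq0$, define
\[
\phi_{a,0}=z^{(2-2g_X)a}\,\frac{Z_a^*(z^a)}{p_{a+1}(z^{a+1})},\qquad
\phi_{a,l}=z^{(2-2g_X)a}\,Z_a(z^a\LL^{-1-l})\quad(l\geq1).
\]
We encode a partition $\lambda$ with at most $n$ rows by $b\in\NN^n$, where
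$b_i=\lambda_i-\lambda_{i+1}$ is the number of columns of height $i$. Thus
$|\lambda|=\sum ib_i$. Put
\begin{equation}\label{w}
w_b=\prod_{s\in\lambda}\phi_{a(s),l(s)}
=\prod_{1\leq i\leq j\leq n}\ 
\prod_{b_i+\dots+b_{j-1}\leq a<b_i+\dots+b_j}\phi_{a,j-i}.
\end{equation}
In the second expression, the pair $(i,j)$ collects the boxes of row $i$ which
lie in columns of height $j$.

\begin{prop}\label{product}
Modulo $T^{n+1}$, we have
\[
\Omega=\sum_{b\in\NN^n}T^{\sum ib_i}\,w_b\,H_b(z^{b_1},\dots,z^{b_n}).
\]
\end{prop}

\begin{proof}
Fix $\lambda$. By Proposition \ref{jordan} and \eqref{det}, its contribution to
$\Omega$ is $T^{|\lambda|}z^{(2-2g_X)\sum a(s)}$ times
\begin{equation}\label{chains}
\sum_{(d_j)}\LL^{-\Delta(\alpha)}
\Big\langle\Ch^-_\alpha,\bigotimes_j\det V_j\Big\rangle z^{-\sum d_j},
\end{equation}
where $\Ch^-_\alpha\subset\Ch_\alpha$ is the locus where $V_1$ is negative. Put
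$I=\{i:b_i>0\}$. The saturations of the $V_j$ in $V_1$ form a point $W_\bullet$
of some $\Fl^-(I,e)$. We count the chains with a given saturation. By
\S\ref{sec stacks}, we may assume that $W_\bullet$ has been refined to a full
flag.

We have $V_1=W_{r_1}$. For $j=2,3,\dots$ in turn, we must choose a subsheaf
$V_j$ of full rank in $U=V_{j-1}\cap W_{r_j}$. The bundle $U$ inherits a full
flag $U_\bullet$, with graded pieces $P_1,\dots,P_{r_j}$. The graded pieces of
$V_j$ are $P_i(-D_{ij})$, for effective divisors $D_{ij}$ of some degrees
$l_{ij}$. Given these divisors and $V_j\cap U_{i-1}$, the choices of
$V_j\cap U_i$ form a torsor under
$\Hom(P_i(-D_{ij}),U_{i-1}/(V_j\cap U_{i-1}))$. This space has dimension
$l_{1j}+\dots+l_{i-1,j}$. So the chains with given $(l_{ij})$ form an iterated
affine fibration of dimension $\sum(r_j-i)l_{ij}$ over $\prod X^{(l_{ij})}$.
Here $(i,j)$ runs over the boxes of $\lambda$ with $j\geq2$.

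Fix such a box, and put $t=\lambda_i$ and $a=t-j+1$. The divisor $D_{ij}$ is
subtracted from the determinants of the $a$ bundles $V_j,\dots,V_t$. Lowering
$d_{j'}$ by one raises $\Delta$ by $r_{j'-1}-r_{j'+1}$. So each unit of $l_{ij}$
raises $\Delta$ by $r_{j-1}+r_j-r_t-r_{t+1}$, starting from $\dim\Fl(I,e)$.
Summing over $l_{ij}$, we find that this box contributes the factor
\[
Z_a\big(z^a\LL^{r_t+r_{t+1}-i-r_{j-1}}\big)=Z_a(z^a\LL^{-1-l}),
\qquad l=r_{j-1}-i^*,\quad i^*=r_t+r_{t+1}+1-i.
\]
The map $i\mapsto i^*$ reverses the order of the rows of length $t$, and the box
$(i^*,j-1)$ has arm $a$ and leg $l$. Each box with positive arm arises once in
this way. Hence \eqref{chains} equals
\[
\prod_{a(s)>0}Z_{a(s)}\big(z^{a(s)}\LL^{-1-l(s)}\big)\cdot
v_I\sum_{e\in\NN^I}f_I(e)\,z^{\sum b_ie_i},
\]
where $f_I$ is formed with $c=b$. By Corollary \ref{regular}, the last sum is
$H_b(z^{b_1},\dots,z^{b_n})/\prod_{i\in I}p_{b_i}(z^{b_i})$.

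It remains to compare with \eqref{w}. The constant $v_I$ has one factor for each
box with $a(s)=0$, namely $v_1$ if $l(s)=0$ and $Z_0(\LL^{-1-l(s)})$ otherwise.
The boxes with $l(s)>0$ therefore match. For those with $l(s)=0$ in a row
$i\in I$, use
\[
\prod_{a=0}^{b_i-1}\frac{Z_a^*(z^a)}{p_{a+1}(z^{a+1})}
=\frac{v_1}{p_{b_i}(z^{b_i})}\prod_{a=1}^{b_i-1}Z_a(z^a\LL^{-1}).\qedhere
\]
\end{proof}

\section{Motivic mirror symmetry}\label{sec mirror}

In this section we express the class $\Theta$ of Proposition \ref{hn} as a sum
over roots of unity, and we compare the sums in the two settings.

\subsection{Poles at roots of unity}

For a root of unity $\zeta\in\CC$, put
\[
N=\lcm(m_X,\ord\zeta),\qquad\Psi_\zeta(x)=\prod_{a=0}^{N-1}Z_a(\zeta^ax).
\]

\begin{prop}\label{poles}
We have
\[
\Theta=\sum_{\zeta^{n_X}=1}\frac{\zeta^d}{N}\,
S_{n_X/N}\big(N(g_X-1),\Psi_\zeta\big).
\]
Here $S_j(\tau,\Psi)\in R$ is determined by the integers $j,\tau$ and the series
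$\Psi$, by a rule which is the same in both settings and for all $\zeta$.
\end{prop}

\begin{proof}
Let $\Xi(z)$ be the coefficient of $T^{n_X}$ in $\log\Omega$. By Proposition
\ref{product}, it lies in the subring of $R((z))$ obtained from
$R\langle z\rangle$ by inverting $z$ and all $1-z^j$. If
$F\in R\langle z\rangle$, then $F-F(\zeta)$ is divisible by $1-z/\zeta$ in
$R\langle z\rangle$. So $\Xi$ is the sum of finitely many polar parts at roots
of unity and a series whose coefficients tend to zero. To find the polar part at
$\zeta$, we substitute $z=\zeta\exp(-\eps/N)$ and expand in $R((\eps))$.

Call a function of $\nu\in\NN^n$ \emph{regular} if it has the form
$F(\eps\nu,\eps)$ with $F\in R[[x_1,\dots,x_n,\eps]]$. Suppose that
$a=N\ell(\nu)+c$, where $\ell$ is a sum of coordinates and $c\geq0$ is fixed.
Then $Z_a=Z_c$ and $z^a=\zeta^c\exp(-\ell(\eps\nu)-c\eps/N)$. By Lemma
\ref{zeta}(ii), $\phi_{a,l}$ and its inverse are regular, unless $l=0$ and
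$N\mid c+1$.

\emph{Step 1: the terms with $b=N\nu$.} We multiply the factors in strips of $N$
consecutive boxes. For $t\geq0$ we have
\[
\prod_{c=0}^{N-1}\phi_{Nt+c,0}=\frac{\Phi_0(\eps t,\eps)}{1-\exp(-\eps(t+1))},
\qquad
\prod_{c=0}^{N-1}\phi_{Nt+c,l}=\Phi_l(\eps t,\eps)\quad(l\geq1),
\]
for units $\Phi_l\in R[[x,\eps]]$. Put $\tau=N(g_X-1)$ and $y=\exp(-x)$. The
powers of $z$ in a strip multiply to $\exp(2\tau\eps t+(g_X-1)(N-1)\eps)$. Hence
\begin{equation}\label{symbol}
\Phi_0(x,0)=y^{-2\tau}(1-y)\Psi_\zeta(y\LL^{-1}),\qquad
\Phi_l(x,0)=y^{-2\tau}\Psi_\zeta(y\LL^{-1-l})\quad(l\geq1).
\end{equation}
The first formula makes sense because $(1-y)\Psi_\zeta(y\LL^{-1})$ is an element
of $R\langle y\rangle$ divided by a complex polynomial which does not vanish at
$1$.

Put $u_\nu=w_{N\nu}$. Raising $\nu_h$ by one moves some endpoints in \eqref{w}
by one strip. This gives
$\eps(\nu_h+1)u_{\nu+1_h}=A_h(\eps\nu,\eps)\,u_\nu$, where
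\[
A_h(x,\eps)=\frac{x_h+\eps}{1-\exp(-x_h-\eps)}\cdot
\frac{\prod_{i\leq h\leq j}\Phi_{j-i}(x_i+\dots+x_j,\eps)}
{\prod_{i\leq h<j}\Phi_{j-i}(x_i+\dots+x_{j-1},\eps)}.
\]
So Lemma \ref{wkb} applies to $U=\sum_\nu u_\nu t_1^{\nu_1}\cdots t_n^{\nu_n}$.
It shows that $\eps\log U$ has no pole in $\eps$. By \eqref{symbol}, its value
at $\eps=0$ only depends on $\tau$ and $\Psi_\zeta$. We define
$S_j(\tau,\Psi_\zeta)$ to be the sum of the coefficients in this value of the
monomials $t^\nu$ with $\sum i\nu_i=j$.

\emph{Step 2: the remaining factors.} Write $b=N\nu+c$ with $0\leq c_i<N$, and
fix $c$. By \eqref{w}, the ratio $w_b/w_{N\nu}$ is a fixed finite product of
factors $\phi_{a,l}^{\pm1}$ of the form considered above. Those with $l=0$ have
$N\nu_i\leq a<N\nu_i+c_i$, so $N\nmid a+1$. Hence the ratio is a regular
function of $\nu$. So is $H_b(z^{b_1},\dots,z^{b_n})$, by Corollary
\ref{regular}.

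Set $t_i=T^{Ni}$, and work modulo $T^{n+1}$. By Proposition \ref{product} and
Lemma \ref{wkb}(ii), the quotient $\Omega/U$ has no pole in $\eps$. Its constant
term in $T$ is $1$, so $\log\Omega-\log U$ has no pole either.

We have $1-z/\zeta=\eps/N+O(\eps^2)$. So $\Xi$ has no pole at $\zeta$ unless
$N\mid n_X$, which means that $\zeta^{n_X}=1$. In that case its polar part is
\[
\frac{S_{n_X/N}(\tau,\Psi_\zeta)}{N}\cdot\frac1{1-z/\zeta}.
\]
Now take the coefficient of $z^e$ in $\Xi$, let $e\to\infty$ with $e\equiv-d$
modulo $n(2g-2)$, and apply Proposition \ref{hn}.
\end{proof}

\begin{ex}
Let $n=m=2$. We have $S_1=\Phi_0(0,0)$, so in setting (A)
\[
\Theta=\frac{v_1}2\big(Z_1(\LL^{-1})-Z_1(-\LL^{-1})\big)
=v_1\sum_{l\text{ odd}}[\Sym^lM(C')_\kappa]\,\LL^{-l}.
\]
On homology these are the odd exterior powers which Hitchin \cite{Hit} found in
rank two.
\end{ex}

\subsection{Proofs of the main results}

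\begin{proof}[Proof of Theorem \ref{main}]
Write $\Theta^C$ and $\Theta^\sigma$ for $\Theta$ in settings (A) and (B). By
Lemmas \ref{covers} and \ref{bb} and the orthogonality of characters,
\begin{equation}\label{sides}
\begin{aligned}
\Theta^C&=\frac{\LL^{(1-g)n^2}[M(J)]}{\LL-1}\,[M(\cM_L)_\kappa],\\
\frac1m\sum_{\sigma\in G}\kappa(\sigma)^d\,\Theta^\sigma
&=\frac{\LL^{(1-g')n'^2}[M(J)]}{\LL-1}\,[M(\cM_\gamma)_\kappa].
\end{aligned}
\end{equation}
We show that the left sides are equal. For $h\mid n'$ and a root of unity
$\zeta$, put
\[
\Psi_{h,\zeta}(x)=\prod_{a=0}^{m-1}\prod_{\xi\in\mu_h}Z_a^C(\zeta^a\xi x),
\qquad
s(h,\zeta)=\frac1{mh}\,S_{n'/h}\big(mh(g-1),\Psi_{h,\zeta}\big).
\]
We use $s(h,\zeta)$ only when $\Psi_{h,\zeta}$ is one of the series occurring in
Proposition \ref{poles}. Both quantities only depend on $\zeta$ modulo $\mu_h$.

In (A), take $\zeta\in\mu_n$ and put $h=\ord(\zeta^m)$. Then $N=mh$ and
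$\Psi_\zeta=\Psi_{h,\zeta}$. In (B), take $\xi\in\mu_{n'}$ of order $h$. Then
$N=h$ and $N(g'-1)=mh(g-1)$, and Lemma \ref{zeta}(i) gives
$\Psi_\xi=\Psi_{h,\kappa(\sigma)}$. So Proposition \ref{poles} yields
\begin{align}
\Theta^C&=\sum_{h\mid n'}\ \sum_{\ord(\zeta^m)=h}\zeta^d\,s(h,\zeta),
\label{sumA}\\
\frac1m\sum_{\sigma\in G}\kappa(\sigma)^d\,\Theta^\sigma
&=\sum_{h\mid n'}\ \sum_{\eta\in\mu_m}\ \sum_{\ord\xi=h}
(\eta\xi)^d\,s(h,\eta\xi).\label{sumB}
\end{align}
Fix $h$. If $h$ is prime to $m$, then $(\eta,\xi)\mapsto\zeta=\eta\xi$ matches
the terms of the two inner sums bijectively. Otherwise, let $q$ be a prime
dividing $h$ and $m$. Multiplying $\zeta$, respectively $\eta$, by a primitive
$q$th root of unity preserves the index set and the value of $s$. It multiplies
each term by the $d$th power of that root, which is not $1$ because $d$ is prime
to $n$. So both inner sums vanish. Thus \eqref{sumA} and \eqref{sumB} are equal.

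We have $(g-1)n^2-(g'-1)n'^2=d_\gamma$, and $[M(J)]$ is invertible in $R$. Hence
\eqref{sides} gives
\[
[M(\cM_L)_\kappa]=[M(\cM_\gamma)_\kappa\{d_\gamma\}]
\]
in $R$, and therefore in the Grothendieck group of numerical motives, which
embeds in $R$. Both motives are abelian Chow motives by Theorem \ref{abelian},
so they are isomorphic by (M3). As $\gamma\mapsto\kappa(\gamma)$ is a bijection
onto the characters of $\Gamma$, summing over $\gamma$ gives the second
statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chi}]
As we have just seen, in (B) the series $\Psi_\xi$ only depends on $\xi$ through
its order $h$. The sum $\sum_{\ord\xi=h}\xi^d$ is the same for all $d$ prime to
$n$. So every $\Theta^\sigma$ is independent of $d$. The curve $C'$ and the
integer $d_\gamma$ only depend on $\ker\kappa$, and $\kappa\mapsto\kappa^d$
permutes the characters with a given kernel. By the equality of the two lines of
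\eqref{sides}, the sum of the $[M(\cM_L)_\kappa]$ over these characters is
therefore independent of $L$. We conclude by Theorem \ref{abelian} and (M3).
\end{proof}

\appendix

\section{Logarithms of hypergeometric series}

In this appendix $R$ is any commutative $\QQ$-algebra, $x=(x_1,\dots,x_n)$ and
$t=(t_1,\dots,t_n)$. An element of $R((\eps))[[t]]$ \emph{has no pole} if it
lies in $R[[\eps]][[t]]$.

\begin{lemma}\label{wkb}
Let $U=\sum_{\nu\in\NN^n}u_\nu t^\nu\in R((\eps))[[t]]$ with $u_0=1$. Suppose
that there are $A_1,\dots,A_n\in R[[x,\eps]]$ with
$\eps(\nu_i+1)u_{\nu+1_i}=A_i(\eps\nu,\eps)\,u_\nu$ for all $i$ and $\nu$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The series $\eps\log U$ has no pole, and its value at $\eps=0$ only
depends on the $A_i(x,0)$.
\item For every $F\in R[[x,\eps]]$, the series
$\mathcal E(F)=U^{-1}\sum_\nu F(\eps\nu,\eps)\,u_\nu t^\nu$ has no pole.
\end{enumerate}
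\end{lemma}

\begin{proof}
Put $D_i=t_i\,\partial/\partial t_i$ and $y_i=\eps D_i\log U=\mathcal E(x_i)$.
The hypothesis and the Leibniz rule give
\begin{equation}\label{riccati}
y_i=t_i\,\mathcal E(A_i),\qquad
\mathcal E(x_iF)=(y_i+\eps D_i)\,\mathcal E(F).
\end{equation}
Suppose that the $y_i$ have no pole in degrees $\leq j$ in $t$. This holds for
$j=0$, as they have no constant term. Since $\mathcal E(1)=1$, the second
identity shows that, in degrees $\leq j$,
\begin{equation}\label{expect}
\mathcal E(F)\text{ has no pole and }\mathcal E(F)\equiv F(y,0)\pmod\eps
\end{equation}
for every monomial $F$. Each coefficient of $\mathcal E(F)$ is $R$-linear and
continuous in $F$, for the $(x,\eps)$-adic and $\eps$-adic topologies. So
\eqref{expect} holds in these degrees for all $F$. The first identity of
\eqref{riccati} now shows that the $y_i$ have no pole in degrees $\leq j+1$. By
induction, \eqref{expect} holds in all degrees, which proves (ii).

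Modulo $\eps$ we obtain the equations $y_i=t_iA_i(y,0)$, which determine the
$y_i$ modulo $\eps$ degree by degree. The series $\eps\log U$ has no constant
term and satisfies $D_i(\eps\log U)=y_i$. This proves (i).
\end{proof}

\end{document}
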